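\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\vr}{\varrho}
\newcommand{\vm}{\mathbf m}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\bA}{\mathbb A}
\newcommand{\bJ}{\mathbb J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fN}{\mathfrak N}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\Div}{\operatorname{div}_x}
\newcommand{\cc}{\mathrm{c.c.}}
\newcommand{\tin}{t^{\rm in}}
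\newcommand{\tout}{t^{\rm out}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Non-computability of solutions to the Euler equations\\ via a cascade of acoustic resonators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Finite volume schemes for the complete Euler system converge, under uniform bounds and up to a subsequence, to dissipative measure--valued solutions. One may hope that a further admissibility criterion, or a passage to statistics, singles out a solution that depends continuously on the data and can be computed. We show that this is impossible, already in one space dimension, near a constant state and without shocks. For every $\alpha<1$ we construct a datum that is the $C^\alpha$ limit of two sequences of smooth data whose smooth solutions stay a fixed distance apart. Hence no selection of weak or measure--valued solutions is continuous, and the range of $\alpha$ is sharp. We then construct a computable $C^\alpha$ datum that has entropy solutions, although none of its bounded weak or measure--valued entropy solutions has computable cell averages. The proof rests on an explicit cascade of parametric amplifiers formed by the entropy field.
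\end{abstract}

\tableofcontents

\section{Introduction}

The Euler equations of gas dynamics express the balance of mass, momentum and energy in an inviscid compressible fluid. Their smooth solutions may break down in finite time, and a weak solution is admitted only if it complies with the Second law. In several space dimensions this requirement does not restore uniqueness \cite{DS,CDK,FKKM}. Numerical analysis has responded by enlarging the concept of solution. Fjordholm et al.\ \cite{FKMT} proposed to compute measure--valued solutions from ensembles of perturbed data. Feireisl, Luk\'a\v cov\'a-Medvi\v dov\'a and Mizerov\'a \cite{FLM} proved that Lax--Friedrichs-type schemes generate \emph{dissipative measure--valued} (DMV) solutions, provided the numerical density and energy obey uniform bounds. They also obtained strong convergence for as long as a smooth solution exists.

This leaves the question of what should be computed when there is no smooth solution. Non-uniqueness alone does not answer it, since a better criterion might discard the additional solutions. Selection procedures for (DMV) solutions yield semiflows that are measurable in the data, see Breit, Feireisl and Hofmanov\'a \cite{BFH} and the survey \cite{F}. In one dimension, data of small total variation generate a Lipschitz semigroup. Its extension to larger classes of bounded data is Open Problem~5 of Bressan \cite{B}, and positive results are available for $2\times2$ systems \cite{BMV,CFK}. In the opposite direction, Chen, Vasseur and Yu \cite{CVY} found non-unique continuous solutions of certain $2\times2$ systems, without an entropy condition. Bressan, Jiang and Liu \cite{BJL} gave numerical evidence against continuous dependence for the two-dimensional isentropic system.

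We prove that neither a criterion nor an algorithm can solve the problem for the complete Euler system. The following holds for every H\"older exponent $\alpha<1$, with data arbitrarily close to a constant state in $C^\alpha$.
\begin{itemize}
\item Two sequences of \emph{smooth} one-dimensional solutions have data with a common limit in $C^\alpha$, and yet stay a fixed distance apart (Theorem~\ref{T1}).
\item No selection of weak or (DMV) solutions is continuous, even as a map from $C^\alpha$ to distributions (Theorem~\ref{T2}).
\item There is a \emph{computable} datum that has a continuous entropy solution, but no bounded entropy solution, weak or measure--valued, whose cell averages can be computed to prescribed accuracy (Theorem~\ref{T3}).
\end{itemize}
The last statement is the main result. It applies to all numerical methods at once, and to our knowledge it is the first of its kind for a system of conservation laws. Consequences for finite volume schemes are collected in Corollary~\ref{C}.

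The mechanism is acoustic. Weak oscillations of the entropy form a cavity with three nearly trapped modes of frequencies $\omega$, $2\omega+\Delta$ and $3\omega+\Delta$. A sound wave contained in the data loads the third mode. This mode amplifies the other two by a large power of $\omega$, and then leaks away so slowly that no shock forms. The amplified modes emit a beat of the much lower frequency $\Delta$, which seeds the next cavity. Infinitely many cavities, accumulating at one point, turn an arbitrarily small seed into a fixed effect.

Several ingredients have precedents. Inverse cascades of errors go back to Lorenz \cite{L}, and the view of a fluid as a circuit to Tao \cite{T}. For incompressible fluids, non-uniqueness was derived from instability by Vishik \cite{V}, and from cascades by Coiculescu and Palasek \cite{CP}, Hou et al.\ \cite{HQSZ} and Choi \cite{Ch}. Resonant reflection of sound by entropy waves was studied by Majda and Rosales \cite{MR}, and Temple and Young \cite{TY} showed that it can prevent shocks. The cavity is the phase-shifted grating of optics \cite{HS}. Beating a crude energy estimate by an approximation of high order is Grenier's method \cite{G}. Finally, the passage from a discontinuity to non-computability follows the examples of Aberth \cite{Ab} and of Pour-El and Richards \cite{PR} for ordinary differential equations.

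Section~\ref{S2} recalls the concepts of solution and the Lagrangian form of the equations. Section~\ref{S3} defines the resonators. Section~\ref{S4} constructs an approximate solution in one resonator, and Section~\ref{S5} shows that the whole cascade stays close to an exact smooth solution. The main results are stated and proved in Section~\ref{S6}.

\section{Measure--valued solutions for the Euler system}\label{S2}

We consider the complete Euler system for $U=[\vr,\vm,E]$ in dimension $N=1,2,3$,
\begin{equation}\label{E}
\partial_t\vr+\Div\vm=0,\quad
\partial_t\vm+\Div\frac{\vm\otimes\vm}{\vr}+\nabla_xp=0,\quad
\partial_tE+\Div\Big[(E+p)\frac{\vm}{\vr}\Big]=0,
\end{equation}
with $p=(\gamma-1)(E-|\vm|^2/2\vr)$, $\gamma>1$, and the entropy $s=\frac1{\gamma-1}\log(p/\vr^\gamma)$. We work near the state $\overline U$ given by $\vr=1/\gamma$, $\vm=0$, $p=1$. Any constant state with positive density and pressure reduces to it by scaling and a Galilean transformation.

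\subsection{Weak--strong uniqueness}

On the flat torus $\Omega$ we use (DMV) solutions as defined in \cite[Section 2.2]{FLM}. Only the following property is needed.

\begin{Proposition}[{\cite[Theorem 3.3]{BF}}]\label{WS}
Let $\tilde U$ be a $C^1$ solution of \eqref{E} in $[0,T]\times\Omega$ with positive density and pressure. Then every (DMV) solution $\mathcal V$ with $\mathcal V_{0,x}=\delta_{\tilde U(0,x)}$ satisfies $\mathcal V_{t,x}=\delta_{\tilde U(t,x)}$ almost everywhere.
\end{Proposition}

On $\R^N$, a \emph{bounded measure--valued solution} is a Young measure $\mathcal V_{t,x}$ supported in a fixed compact subset of $\{\vr>0,\ p>0\}$ whose moments satisfy \eqref{E} and $\partial_t(\vr s)+\Div(s\vm)\ge0$ in distributions, with atomic initial data. Bounded entropy weak solutions away from vacuum and zero pressure are the atomic case.

For such solutions weak--strong uniqueness is local. If $\tilde U$ is a smooth solution, the relative entropy $\mathcal H$ and its flux $\mathcal Q$ satisfy
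\[
\partial_t\av{\mathcal V;\mathcal H}+\Div\av{\mathcal V;\mathcal Q}\le C\av{\mathcal V;\mathcal H},\qquad|\mathcal Q|\le c_{\mathcal V}\mathcal H,
\]
see \cite[Chapter 5]{D} and \cite{BDS}. The speed $c_{\mathcal V}$ depends only on a compact set containing the values of $\mathcal V$ and $\tilde U$. Integration over cones gives
\begin{equation}\label{loc}
\text{equal data for }|x-x_0|<d+c_{\mathcal V}T\quad\Longrightarrow\quad\mathcal V_{t,x}=\delta_{\tilde U(t,x)}\ \text{ for }|x-x_0|<d,\ t<T.
\end{equation}

\begin{Definition}
A uniformly continuous datum is \emph{computable} if it has a computable modulus of continuity and an algorithm returns its value at any rational point to any prescribed accuracy. A solution $\mathcal V$ has \emph{computable cell averages} if an algorithm returns $\int_B\av{\mathcal V_{t,x};U}\,dx\,dt$ to any prescribed accuracy, for every space--time box $B$ with rational vertices.
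\end{Definition}

\subsection{Lagrangian form}

Let $N=1$, let $y$ be the mass coordinate and $u$ the velocity. For smooth solutions, $1/\vr=\gamma A(y)p^{-1/\gamma}$, where $A$ is a function of the entropy and does not depend on time. Put
\[
\beta=\frac{\gamma+1}{2\gamma},\qquad r=\int_1^pz^{-\beta}dz,\qquad b(r)=p^{-\beta}=1-\beta r+O(r^2).
\]
Then \eqref{E} is equivalent to the following system for $W=(r,u)$:
\begin{equation}\label{Lg}
b(r)\bA\,\partial_tW+\bJ\,\partial_yW=0,\qquad
\bA=\begin{pmatrix}A&0\\0&1\end{pmatrix},\quad\bJ=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\end{equation}
We call $R=(r+u)/2$ and $L=(r-u)/2$ the right-going and left-going components. For any other vector $f$ they are denoted by $f^R,f^L$. Where $A=1$ we have $b\,\partial_tR+\partial_yR=0$ and $b\,\partial_tL-\partial_yL=0$.

The right-going \emph{simple wave} with trace $G(t-y_*)$ at $y=y_*$ is given by
\begin{equation}\label{sw}
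L=0,\qquad R(t,y)=G(s),\qquad t=s+y_*+(y-y_*)\,b(G(s)).
\end{equation}
Suppose $|G^{(j)}|\le\kappa\omega^{j-1}$ for $0\le j\le3$, with $\kappa$ small and $\omega\ge1$. Then \eqref{sw} solves \eqref{Lg} with $A=1$ for $|y-y_*|\le2$, and $|\partial_t^jR|\le C\kappa\omega^{j-1}$. It vanishes unless $t-y$ lies in the convex hull of the support of $G$. Left-going simple waves are obtained by reflection.

\section{Acoustic resonators}\label{S3}

\subsection{Parameters}

Fix a rational $a\in(0,1/4]$. Let $C_*\ge1$ be the integer in \eqref{gr} below, which depends only on $\gamma$. Choose integers
\[
K_*=C_*+4,\qquad Q\ge\max\{20/a,\ 2K_*+2\},\qquad K=C_*Q+K_*+1.
\]
Integers $l_0,N_0,M$ and a small rational $\delta>0$ will be fixed in Section~\ref{S4}, in terms of $a,Q,K$. The frequency, position and lifetime of the $k$-th resonator are
\[
\omega_k=\exp(Q^k),\qquad y_k=Q^{-5k(k-1)/2},\qquad w_k=Q^{-3k}y_k.
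\]
Thus $y_{k+1}=w_k/\log^2\omega_k$, $y_k=w_k\log^3\omega_k$ and $1/w_k=\omega_k^{o(1)}$. The level $k$ is always large. When it is fixed we write $\omega=\omega_k$, $w=w_k$ and
\[
\ep=\frac1\omega,\quad\Delta=\omega_{k-1}=\omega^{1/Q},\quad\eta=\Delta^{-1/8},\quad\lambda=\omega^{-a},\quad\ell=\lambda\log^2\omega,\quad\xi=y-y_k-\ell.
\]
Note that
\begin{equation}\label{small}
\lambda^{1/2}\le\Delta^{-10},\qquad\theta:=\frac1{\lambda\omega}\le\lambda^3.
\end{equation}

\subsection{The entropy profile}

Fix three smooth cut-off functions, computable together with their derivatives. The function $0\le\chi\le1$ is supported in $(-1,1)$ and equals $1$ on $[-\frac12,\frac12]$. The function $\chi_-$ decreases from $1$ on $(-\infty,-1]$ to $0$ on $[0,\infty)$. The function $\chi_0\ge0$ is supported in $(-2,-1)$ and has integral one. Put
\[
\nu_1=\omega,\quad\nu_2=2\omega+\Delta,\quad\nu_3=3\omega+\Delta,\qquad\kappa_n=(2n\lambda/w)^{1/2}\quad(n=1,2,3),
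\]
and $\nu_n=n\omega$, $\kappa_n=1$ for $4\le n\le N_0$. Define
\begin{equation}\label{Ak}
\begin{split}
P_n(\xi)&=\chi(\xi/\ell)\sech(\xi/\lambda)+\kappa_n\chi_-(\xi/\lambda)+\omega^{-4K}\big(1-\chi_-(\xi/\lambda)\big),\\
A_k(y)&=\sum_{n=1}^{N_0}\frac{4P_n'(\xi)}{\nu_nP_n(\xi)}\sin(2\nu_n\xi).
\end{split}
\end{equation}
We have $|P_n^{(j)}|\le C\lambda^{-j}P_n$. Up to a constant factor, $P_n$ is non-decreasing for $\xi\le0$ and non-increasing for $\xi\ge0$. For $\xi\ge0$ all $P_n$ equal one function $P$. The function $A_k$ is smooth, supported in $|\xi|<\ell$, and
\begin{equation}\label{Ab}
|A_k|\le C\omega^{a-1},\qquad|A_k'|\le C\omega^a.
\end{equation}

\subsection{Pumps and signals}

Put $g=\pi\beta/8$ and
\[
\sigma_k=\omega_k^{-(2+a)Q-11/8},\qquad\eta_0=\omega\lambda^{-1/2}\sigma_k,\qquad\fN=\log(\eta/\eta_0).
\]
Then $\sigma_{k-1}=\ep^2\lambda\eta^3/\Delta$, $\eta_0\le\omega^{-2Q}$ and $Q\log\omega\le\fN\le3Q\log\omega$. Let $z_p\ge0$ vanish for $t\le-2w$ and solve $\dot z_p+3z_p/w=c\,\chi_0(t/w)$, where $c>0$ is fixed by
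\begin{equation}\label{zp}
\sqrt2\,g\int_0^\infty z_p\,dt=\fN.\qquad\text{Then}\quad\int_\R z_p\,dt\le\frac{e^6\,\fN}{\sqrt2\,g}.
\end{equation}
The \emph{pump} of level $k$ is
\[
G_k^p(s)=\frac{\ep\lambda c}{\kappa_3}\,\chi_0(s/w)\,e^{i\nu_3(s+\ell)}+\cc
\]

\begin{Definition}
A \emph{signal} of level $k$ is a real function
\[
G(s)=G_0(s)+\Big(e^{i\vartheta}G^+(s)e^{i\omega s}+\sum_{n=1}^{l_0}G_n(s)e^{in\omega s}+\cc\Big),\qquad\vartheta\in\R,\quad G^+\ge0,
\]
whose envelopes are supported in $|s|\le y_{k+1}$ and satisfy
\[
\|G_0\|_{C^M}\le\omega^{-Q},\qquad\|G^+\|_{C^M}\le\omega^\delta\int G^+,\qquad\|G_n\|_{C^M}\le\omega^{-1/16}\sigma_k\quad(n\ge1).
\]
Its \emph{strength} is $\fm=\sigma_k^{-1}\int G^+$. It is \emph{active} if $\omega^{-\delta}\le\fm\le\omega^\delta$, and \emph{idle} if $G=G_0$.
\end{Definition}

The next proposition describes how one resonator transmits a signal.

\begin{Proposition}\label{P}
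Let $k$ be large and let $G$ be an active or idle signal of level $k$. There are a signal $G'$ of level $k-1$ and a function $Z=(r,u)$ on $\R\times[y_k/2,y_{k-1}/2]$ with the following properties. The functions $\partial_t^jZ$, $j\le3$, are continuous, and for $j\le2$ they are piecewise $C^1$ in $y$.
\begin{enumerate}
\item[(i)] With $A=1+A_k$, we have $|\partial_t^j(b(r)\bA\partial_tZ+\bJ\partial_yZ)|\le\omega^{-K}$ for $j\le2$.
\item[(ii)] $Z=0$ unless $-y_k/10\le t-y\le3y_k/2$. At $y=y_k/2$ we have $R=(G^p_k+G)(t-y)$, and $L=0$ unless $|t-3y_k/2|\le y_k/10$. At $y=y_{k-1}/2$ we have $R=G'(t-y)$ and $L=0$.
\item[(iii)] $|Z|\le\omega^{-1/2}$, and $\omega^{1-j}|\partial_t^jZ|\le C_0z_p(t-y_k)+1$ for $1\le j\le3$, with an absolute constant $C_0$. For $0\le j\le3$, we have $\omega^{1-j}|\partial_t^jZ|\le\lambda^{1/4}$ at $y=y_k/2$, and $|\partial_t^jZ|\le1$ for $y\ge3y_k/2$.
\item[(iv)] If $G$ is idle, so is $G'$. If $G$ is active, then $G'^+=\fm^3\sigma_{k-1}S$, where $S$ depends only on $G^+/\int G^+$ and $\Delta^{-\delta}\le\int S\le\Delta^\delta$.
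\item[(v)] The quantity $\sup_{0\le t\le y_k}|r(y_k+t,y_k+\ell)-2\ep z_p(t)\cos\nu_3t|$ is at most $\ep\eta^{7/4}$ if $G$ is idle, and at least $\ep\eta^{5/4}$ if $G$ is active.
\end{enumerate}
\end{Proposition}

\section{Consistency}\label{S4}

This section proves Proposition~\ref{P}. We write $t$ for $t-y_k$, use $\xi$ as the space variable, and seek the solution in the form $\ep W$. Let $b_K$ be the Taylor polynomial of $b$ of degree $4K$, and set
\[
\cL W=\bA\partial_tW+\bJ\partial_\xi W,\qquad\cN(W)=(1-b_K(\ep r))\bA\partial_tW,\qquad\Res(W)=\cL W-\cN(W).
\]
We first work in the \emph{gap} $-\ell-y_k/2\le\xi\le-\ell$ and the \emph{layer} $|\xi|\le\ell$. In the gap put $\tin=t-(\xi+\ell)$ and $\tout=t+(\xi+\ell)$. In the layer put $\tin=\tout=t$. Only times with $\tout\le2T_1$ are considered, where $T_1=w\log^2\omega$.

\subsection{Profiles and weights}

A \emph{profile} is a real finite sum $F=\sum F_{n,l}(t,\xi)e^{i(n\omega+l\Delta)t}$. Products and derivatives are formed coefficientwise, treating $\omega t$ and $\Delta t$ as independent phases. The harmonic $(n,l)$ is \emph{slow} if $n=0$. It is \emph{neutral} if $n=3l$, and \emph{charged} otherwise. With $(l_1,l_2,l_3)=(0,1,1)$, the harmonics $(n,l_n)$ are \emph{resonant}. The other harmonics with $1\le n\le3$ are \emph{sidebands}.

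All profiles will satisfy the following support conditions.
\begin{enumerate}
\item[(S)] In the layer $F=0$ for $t<-2w$. In the gap $F^R=0$ unless $-2w\le\tin\le y_{k+1}$, and $F^L=0$ for $\tout<-2w$. Charged coefficients vanish for $\tin<-y_{k+1}$.
\end{enumerate}
These conditions are preserved by $\cN$, because in the gap $\cN^R$ is a multiple of $\partial_tR$ and $\cN^L$ is a multiple of $\partial_tL$.

With $\tau=\max\{\tout,0\}$, the \emph{weight} of a harmonic is $\eta e^{-\tau/w}$, multiplied
\[
\text{by }\ \exp\Big(-\sqrt2\,g\int_\tau^\infty z_p\Big)\ \text{ if it is charged},\qquad\text{and by }\ P(\xi)^{1/2}\ \text{ if }n\ne0,\ \xi>0.
\]
For $\tout\le y_{k+1}$ and $\xi\le0$ the weight is comparable to $\eta$ for neutral harmonics and to $\eta_0$ for charged ones, since $y_{k+1}\sup z_p\to0$. The norm $\|F\|$ is the supremum of all $|\partial_t^jF_{n,l}|$, $j\le m$, divided by the weight. Subscripts restrict it to the gap or the layer. For functions of time alone we use the weight at $\xi=0$.

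The order $m$ starts at $M$ and drops by a bounded amount in each step below. The total loss $M_0$ depends only on $a,Q,K$. We write $X\lesssim Y$ for $X\le C\omega^{C'\delta}Y$, where $C'$ does not depend on $\delta$ or $M$. Factors $\omega^{o(1)}$ are thus absorbed. At the end we choose $\delta$ so small that each of the finitely many factors $\omega^{C'\delta}$ is at most $\Delta^{1/64}$. The symbol $O(Y)$ denotes an \emph{unweighted} bound $\lesssim Y$ for the coefficients and their time derivatives.

A charged harmonic of a product has a charged factor, and a harmonic with $n\ne0$ has a factor with $n\neq0$. Hence
\begin{equation}\label{prod}
\|FF'\|\lesssim\eta\,\|F\|\,\|F'\|.
\end{equation}

For $1\le n\le3$ define the mode $\Phi_n$ in the layer and the projection $\av F_{n,l}$ by
\[
(\Phi_n^R,\Phi_n^L)=\tfrac12P_n\,(e^{-i\nu_n\xi},e^{i\nu_n\xi}),\qquad
\av F_{n,l}=\frac1{2\lambda}\int_{-\ell}^\ell P_n\big(e^{i\nu_n\xi}F^R_{n,l}+e^{-i\nu_n\xi}F^L_{n,l}\big)d\xi.
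\]
A source $F$ and an incoming wave $H(\tin)$, both subject to (S), are measured by
\[
[F,H]=\sum_{1\le n\le3}\sum_l\|\av F_{n,l}\|+\Delta^{-1}\|F\|_{\rm layer}+\lambda^{-1/2}\big(\|F\|_{\rm gap}+\|H\|\big).
\]

\subsection{The linear problem}

\begin{Lemma}\label{Lin}
Let $[F,H]\le1$, with harmonics $|n|\le N_0$. There is a profile $V$, real-linear in $(F,H)$, continuous in $\xi$ and subject to {\rm(S)}, such that $V^R=H(\tin)$ at the left end of the gap and $V^L_{0,l}(t,\ell)=0$. With
\[
d_{n,l}=\av F_{n,l}+\frac{\kappa_n}\lambda e^{-i\nu_n\ell}\,V^R_{n,l}(t,-\ell),
\]
let the amplitudes $z_n=z_{n,l_n}$ and $z_{n,l}$ vanish for $t<-2w$ and satisfy
\begin{equation}\label{ode}
\begin{gathered}
\dot z_1+\frac{z_1}w=igz_p\bar z_2+d_{1,0},\qquad\dot z_2+\frac{2z_2}w=2igz_p\bar z_1+d_{2,1},\qquad\dot z_3+\frac{3z_3}w=d_{3,1},\\
z_{n,l}=\frac{d_{n,l}}{i(l-l_n)\Delta}\qquad(l\ne l_n).
\end{gathered}
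\end{equation}
Then the following holds.
\begin{enumerate}
\item[(a)] $\|z_n\|\lesssim1$, and $\|z_{n,l}\|\lesssim\Delta^{-1}$ for $l\ne l_n$. Up to a remainder of norm $\lesssim\lambda^{1/2}$, the profile $V$ equals $\sum z_{n,l}\Phi_ne^{i(n\omega+l\Delta)t}+\cc$ in the layer and vanishes in the gap.
\item[(b)] Let $t>y_{k+1}$. Up to remainders of norm $\lesssim\lambda\Delta$, the slow harmonics of $V$ vanish in the layer, and $V^L_{n,l}(t,-\ell)$ equals $e^{-i\nu_n\ell}\kappa_nz_{n,l}$ for $1\le n\le3$ and zero for $n\ge4$.
\item[(c)] $[\cL V-F-\mathcal CV,0]\lesssim\Delta^{-1}$, where $\mathcal CV=igz_p(\bar z_2\Phi_1e^{i\nu_1t}+2\bar z_1\Phi_2e^{i\nu_2t})+\cc$ in the layer and $\mathcal CV=0$ in the gap.
\end{enumerate}
\end{Lemma}

\begin{proof}
\emph{The incoming wave.} In the gap we solve $(\partial_t+\partial_\xi)V^R=F^R$ along characteristics. The weights are comparable to constants on the support, so $\|V^R\|_{\rm gap}\lesssim\lambda^{1/2}$ and $\|d_{n,l}\|\lesssim1$.

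\emph{The amplitudes.} The substitution $z_1=\varphi_1$, $\bar z_2=-i\sqrt2\,\varphi_2$ turns the homogeneous part of the first two equations in \eqref{ode} into
\begin{equation}\label{coop}
\dot\varphi_1=-\varphi_1/w+\sqrt2\,gz_p\varphi_2,\qquad\dot\varphi_2=-2\varphi_2/w+\sqrt2\,gz_p\varphi_1.
\end{equation}
Its propagator from $s$ to $t$ is bounded by $\exp\int_s^t(\sqrt2gz_p-1/w)$. For $s\ge-y_{k+1}$ this is at most a constant times the ratio of the charged weights. The bounds for $z_1,z_2$ follow by Duhamel's formula, and those for their derivatives from the equations. The other amplitudes are immediate.

\emph{Averaging in the layer.} Fix $t$ and a harmonic with $n\ge1$. We solve $i\nu_n\bA v+\bJ v'=f$ approximately. Put
\[
Y^\pm=e^{i\nu_n\xi}v^R\pm e^{-i\nu_n\xi}v^L,\qquad f^\pm=e^{i\nu_n\xi}f^R\pm e^{-i\nu_n\xi}f^L.
\]
The equations read $(v^R)'+i\nu_nv^R+\frac i2\nu_nA_k(v^R+v^L)=f^R$ and $-(v^L)'+i\nu_nv^L+\frac i2\nu_nA_k(v^R+v^L)=f^L$. By \eqref{Ak}, their non-oscillating part is
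\begin{equation}\label{cm}
(Y^+)'=\frac{P_n'}{P_n}Y^++f^-,\qquad(Y^-)'=-\frac{P_n'}{P_n}Y^-+f^+.
\end{equation}
The omitted terms on the right have the form $e^{i\mu\xi}B(\xi)Y$, with $|\mu|\ge\omega$, $|B|\le C/\lambda$, $|B'|\le C/\lambda^2$, and $B$ supported in the layer. If $Y$ solves \eqref{cm}, then $(I+\sum e^{i\mu\xi}B/(i\mu))Y$ has the same boundary values and solves the full equations up to $C\theta(|Y|/\lambda+|f|)$. By \eqref{small} this error has norm $\lesssim\lambda^2$ for the solutions below. It remains to solve \eqref{cm} with
\begin{equation}\label{bc}
(Y^++Y^-)(-\ell)=2Y_{\rm in},\qquad Y_{\rm in}=e^{-i\nu_n\ell}V^R_{n,l}(t,-\ell).
\end{equation}

For $n\ge4$ take $f=F_{n,l}$ and $Y^-=-P_n^{-1}\int_\xi^\ell P_nf^+$, and integrate $Y^+$ from $-\ell$. Here $P_n$ is comparable to $1$ for $\xi\le0$. The monotonicity of $P_n$ gives $\|Y\|\lesssim\|Y_{\rm in}\|+\lambda\Delta$, including the factor $P^{1/2}$ in the weight.

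For $1\le n\le3$ take $f=F_{n,l}$ and use the source $f-\zeta\Phi_n$. Since $\Phi_n^+=P_n$ and $\Phi_n^-=0$, a solution is
\[
Y^+=P_n\Big(z_{n,l}+\int_0^\xi\frac{f^-}{P_n}\Big),\qquad Y^-=-\frac1{P_n}\int_\xi^\ell P_n(f^+-\zeta P_n).
\]
The number $\zeta$ is determined by \eqref{bc}, that is, by
\[
\zeta\int_{-\ell}^\ell P_n^2=\int_{-\ell}^\ell P_nf^++\kappa_n\big(2Y_{\rm in}-Y^+(-\ell)\big).
\]
We have $\|Y^+-P_nz_{n,l}\|\lesssim\lambda\Delta$, $\int P_n^2=2\lambda(1+O(\lambda^{1/2}))$ and $\kappa_n^2/2\lambda=n/w$. Therefore
\begin{equation}\label{zeta}
\|\zeta-d_{n,l}+nz_{n,l}/w\|\lesssim\lambda^{1/2}\Delta.
\end{equation}
For $\xi\le0$ we may also write $P_nY^-=\kappa_nY^-(-\ell)+\int_{-\ell}^\xi P_n(f^+-\zeta P_n)$. Using this formula on the left and the previous one on the right, we get $\|Y^-\|\lesssim\lambda^{1/2}$.

For $n=0$ we solve $\bJ v'=F_{0,l}$ with the given $v^R(-\ell)$ and with $v^L(\ell)=0$. Harmonics with $n<0$ are defined by conjugation.

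\emph{The outgoing wave.} In the gap we solve $(\partial_t-\partial_\xi)V^L=F^L$, starting from the trace of the layer solution. The weights are constant along these characteristics.

This proves (a). For $t>y_{k+1}$ we have $Y_{\rm in}=0$, hence $V^L_{n,l}(t,-\ell)=e^{-i\nu_n\ell}Y^+(-\ell)$, which gives (b). Finally, $\cL V=F$ in the gap. In the layer, up to terms of norm $\lesssim\lambda^{1/2}\Delta$, the coefficient $(n,l)$ of $\cL V-F$ equals $(\dot z_{n,l}+i(l-l_n)\Delta z_{n,l}-\zeta)\Phi_n$ for $1\le n\le3$ and zero for $n=0$ or $n\ge4$. Now (c) follows from \eqref{ode} and \eqref{zeta}.
\end{proof}

\subsection{The nonlinear problem}

The quadratic part of $\cN$ is $\beta r\bA\,\ep\partial_tW$, and the other terms carry an extra factor $\ep$. Consider two modes $z'\Phi_{n'}$ and $z''\Phi_{n''}$, where negative indices denote conjugates, and let $n=n'+n''\in\{1,2,3\}$. Insert the first into $r$ and the second into $\partial_tW$. The projection of the result is, up to a relative error $O(\lambda^{1/2}\Delta)$,
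\begin{equation}\label{triad}
\frac{i\beta n''z'z''}{2\lambda}\int\sech^3(\xi/\lambda)\cos^2(\nu_{n'}\xi)\,d\xi\ \approx\ ign''z'z''.
\end{equation}
Summing over the two orders of the factors shows that $\mathcal CV$ has the same projections as the interaction of $z_p\Phi_3e^{i\nu_3t}+\cc$ with the resonant modes of $V$.

Let $W^0$ be given by Lemma~\ref{Lin} for the data $(0,\omega G_k^p)$. These data have size $\lesssim1/\eta$. The profile $W^0$ contains only the harmonics $\pm(3,1)$, and its amplitude is $z_p$. Its quadratic self-interaction has $n\in\{0,\pm6\}$ and so has no projections. Thus $[\Res(W^0),0]\lesssim\Delta^{-1}/\eta\le\eta$.

Let $V^1$ correspond to the data $(0,\omega G)$, which have size $\lesssim1$. For $j\ge1$ let $V^{j+1}$ correspond to $(-\Res(W^j),0)$, where $W^j=W^{j-1}+V^j$. We claim that
\begin{equation}\label{it}
[\Res(W^j),0]\lesssim\eta^j,\qquad j\ge1.
\end{equation}
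Suppose that the data of $V=V^{j+1}$ have size $\lesssim\eta^j$. By Lemma~\ref{Lin}(c) it suffices to estimate $\cN(W^j+V)-\cN(W^j)-\mathcal CV$. There are four kinds of terms.
\begin{itemize}
\item In the gap all factors have an extra $\lambda^{1/2}$, so the contribution to $[\,\cdot\,,0]$ is $\lesssim\lambda^{1/2}\eta^j$.
\item Terms of degree three or more contribute $\lesssim\ep\eta^j$.
\item Products of $V$ with $V$ or with $W^j-W^0$ contribute $\lesssim\eta^{j+1}$, by \eqref{prod}.
\item The product of $V$ with $W^0$, minus $\mathcal CV$, has norm $\lesssim\eta^j$ in the layer, and this norm is counted with the factor $\Delta^{-1}$. By \eqref{triad} and Lemma~\ref{Lin}(a), its projections are $\lesssim\Delta^{-1}\eta^j$.
\end{itemize}
This proves \eqref{it}. We stop at $J=32QK$ and put $W=W^J$. Then $\Res(W)=O(\Delta\omega^{-4K})$.

Each step multiplies the ranges of $n$ and $l$ by a factor depending only on $K$. The initial range of $l$ is $|l|\le1$, whatever $l_0$ is. So we can first choose $l_0$ to bound $|l|$ throughout this section, and then $N_0$ to bound $|n|$.

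\subsubsection*{The amplified modes}

Let $G$ be active. Let $(\varphi_1,\varphi_2)$ start from zero and solve \eqref{coop} with the source $(\omega\kappa_1/\lambda)G^+$ in the first equation. This source is non-negative, has integral $(2/w)^{1/2}\eta_0\fm$, and is supported in $|t|\le y_{k+1}$. Compare with the systems in which both damping rates equal $1/w$, or both equal $2/w$. With \eqref{zp} and $t_*=\frac w3\log\fN$, we obtain
\begin{equation}\label{phi}
\varphi_i\ge0,\qquad\|\varphi_i\|_{C^M}\le\omega^{o(1)}\fm\eta,\qquad\varphi_i\ge\omega^{-o(1)}\fm\eta\quad\text{on }[t_*,t_*+w].
\end{equation}
Here the factors $\omega^{o(1)}$ are uniform in $G$. Indeed, the derivatives of the source are at most $\omega^\delta$ times its integral, while the gain is $e^{\fN}\ge\omega^Q$. If $G$ is idle, put $\varphi_i=0$.

From now on $z_{n,l}$ denotes the sum of the amplitudes of $W^0,V^1,\dots,V^J$. The envelopes $G_n$, $n\ge1$, produce data of size $\lesssim\omega^{-1/16}\le\eta$. Hence, with $\vartheta_1=\vartheta-\omega\ell$,
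\begin{equation}\label{amp}
z_1=e^{i\vartheta_1}\varphi_1+O(\eta^2),\qquad z_2=i\sqrt2\,e^{-i\vartheta_1}\varphi_2+O(\eta^2),\qquad z_3=z_p+O(\eta^2).
\end{equation}

Let $t>y_{k+1}$. The only sidebands that are sums or differences of two resonant harmonics are $(1,1)$ and $(2,0)$. By \eqref{triad}, the corresponding projections of $\cN(W^1)$ are $igz_2\bar z_1$ and $igz_1^2$, up to $O(\eta^3)$. The later residuals have projections $O(\eta^3)$ by \eqref{it}. The projection of any residual on any other sideband is $O(\eta/\Delta)$, since it comes from the error in Lemma~\ref{Lin}(c), from terms of higher degree, or from a product in which one factor is not a resonant mode. Therefore
\begin{equation}\label{side}
z_{1,1}=\frac{gz_2\bar z_1}\Delta+O\Big(\frac{\eta^3}\Delta\Big),\qquad z_{2,0}=-\frac{gz_1^2}\Delta+O\Big(\frac{\eta^3}\Delta\Big),\qquad\text{other sidebands }O\Big(\frac\eta{\Delta^2}\Big).
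\end{equation}

\subsection{The emitted signal}

We return to the unscaled variables $(r,u)=\ep W$. Let $\av{\cdot}_l$ denote the coefficient of the slow harmonic $(0,l)$, where $l\ne0$, and put $D=\partial_t+il\Delta$. Smooth functions of a profile are expanded in Fourier series in the two phases.

\begin{Lemma}\label{Out}
At $\xi=\ell$ we have
\[
\av R_1=i\sqrt2\,e^{-3i\vartheta_1}\frac{\beta g\,\ep^2\lambda}{w\Delta}\,\varphi_1^2\varphi_2+O(\eta\sigma_{k-1}),\qquad\av R_l=O(\eta\sigma_{k-1})\quad(l\ge2).
\]
\end{Lemma}

\begin{proof}
For $t\le y_{k+1}$ both sides are $O(\eta_0)$, which is negligible. Let $t>y_{k+1}$ and $q=p-1=r+\frac\beta2r^2+O(r^3)$. Up to the negligible residual, \eqref{Lg} yields the conservation laws
\[
\partial_t\big(A(q-\beta r^2+O(r^3))\big)+\partial_\xi u=0,\qquad\partial_tu+\partial_\xi q=0,\qquad\partial_t\Big(\frac{Ar^2+u^2}2+O(r^3)\Big)+\partial_\xi(qu)=0.
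\]
At $\xi=-\ell$ we have $R=0$ and $L=O(\ep\lambda^{1/2})$, so
\[
q+u=\tfrac\beta2L^2+O(\ep^3),\qquad qu=-L^2+O(\ep^3).
\]
At $\xi=\ell$ the harmonics with $n\ne0$ are $O(\omega^{-2K})$, the slow ones are $O(\ep\lambda\Delta)$, and $\av L_l=0$. Hence $\av{q-u}_l$, $\av{q+u-2R}_l$ and $\av{qu}_l$ are all $O(\ep^2\lambda^2\Delta^2)$ there.

Let $X$ bound $\av q_l$ and $\av u_l$ in the layer. Integrate the equation for $q+u$ from the left and the equation for $q-u$ from the right. This replaces $X$ by $O(\ep^2\lambda\Delta+\lambda\Delta X)$, at the cost of one time derivative. Starting from $X=O(\ep)$ and repeating this a bounded number of times, we reach $X=O(\ep^2\lambda\Delta)$. Consequently, with all boundary values of $L$ taken at $\xi=-\ell$,
\[
2\av R_l(\ell)=\frac\beta2\av{L^2}_l+\beta D\int_{-\ell}^\ell A\av{r^2}_l\,d\xi+O(\ep^2\lambda^2\Delta^2).
\]
The third conservation law gives
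\[
\frac12D\int_{-\ell}^\ell\av{Ar^2+u^2}_l\,d\xi=-\av{L^2}_l+O(\ep^2\lambda^2\Delta^2).
\]
Next, $r^2-u^2=4RL$. By Lemma~\ref{Lin}(a), the slow part of $RL$ is a combination of the oscillating functions $\ep^2P_n^2e^{\pm2i\nu_n\xi}$, up to $O(\ep^2\lambda^{1/2})$. Thus $\int\av{Ar^2-u^2}_l\,d\xi=O(\ep^2\lambda^{3/2})$. Combining the three relations,
\[
\av R_l(\ell)=-\frac\beta4\av{L^2}_l+O(\ep^2\lambda^{3/2}\Delta).
\]
By Lemma~\ref{Lin}(b),
\[
\av{L^2}_l=2\ep^2\sum_{n=1}^3\kappa_n^2\sum_{l'}z_{n,l'+l}\,\bar z_{n,l'}+O(\ep^2\lambda^{3/2}\Delta).
\]
By \eqref{side}, the double sum is $O(\lambda\eta^4/\Delta)$ for $l\ge2$. For $l=1$ it equals $(\kappa_1^2-\kappa_2^2)gz_2\bar z_1^2/\Delta+O(\lambda\eta^4/\Delta)$. Since $\kappa_1^2-\kappa_2^2=-2\lambda/w$ and $\sigma_{k-1}=\ep^2\lambda\eta^3/\Delta$, the lemma follows from \eqref{amp} and \eqref{small}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P}]
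Multiply $\ep W$ by $\chi_-(\tout/T_1-2)$, and multiply its harmonics with $n\ne0$ by $\chi_-(2\xi/\ell-2)$. Where these factors vary, the weights are at most $2\omega^{-2K}$. So (i) holds in the gap and the layer.

At $\xi=\ell$ we now have $L=0$, and $R$ is a slow profile $G^0(s)=O(\ep\lambda^{1/2})$ in the variable $s=t-2\ell$. This variable equals $t-y$ in the original coordinates. Continue to the right by the simple wave \eqref{sw}. Its trace $G^1$ at $y=y_{k-1}/2$ satisfies
\[
G^1(s)=G^0\big(s-d\,(b(G^1(s))-1)\big),\qquad0<d\le1.
\]
Substitute this identity into itself $3K$ times and use Taylor's formula. Up to $O(\omega^{-2K})$ in $C^3$, we find that $G^1$ is a polynomial in $G^0$ and its derivatives. Its linear part is $G^0$, and each further factor gains $O(\ep\Delta)$. Every charged harmonic contains a charged factor. So Lemma~\ref{Out} remains valid for this profile, apart from the shift and the cut-off.

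Let $G'^+(s)$ be the function $\sqrt2\,\beta g\ep^2\lambda(w\Delta)^{-1}\varphi_1^2\varphi_2$, cut off as above and evaluated at $t=s+2\ell$. The bounds required of it, and property (iv) for active $G$, follow from \eqref{phi}.

The other envelopes have only $M-M_0$ controlled derivatives. We convolve them with a compactly supported kernel of width $\omega^{-\delta/M_0}$ whose moments of orders $1,\dots,M$ vanish. This restores $M$ derivatives at the cost of a factor $C\omega^\delta$. It changes the trace by $O(\omega^{-2K})$ in $C^3$, provided we choose $M\ge M_0+3+3KM_0/\delta$. Call the result $G'$. Its envelopes are supported in $|s|\le y_k$, and
\[
\|G_0'\|_{C^M}\lesssim\ep\lambda^{1/2},\qquad\|G_n'\|_{C^M}\lesssim\eta\sigma_{k-1}.
\]
By the choice of $\delta$ these norms are at most $\Delta^{-Q}$ and $\Delta^{-1/16}\sigma_{k-1}$. Hence $G'$ is a signal of level $k-1$. If $G$ is idle, all profiles are neutral, so $G'$ is idle.

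Finally, add $(G'-G^1)(t-y)\,\chi_-(2-8y/y_{k-1})$ to $R$. This term vanishes for $y\le y_{k-1}/4$. It gives the required trace at $y=y_{k-1}/2$ and preserves (i). The resulting function is $Z$.

Property (ii) follows from (S) and the cut-offs. In the layer $Z=\ep(z_p\Phi_3e^{i\nu_3t}+\cc)+O(\ep\eta)$, while elsewhere $Z=O(\ep\lambda^{1/2})$, and to the right of the layer the frequencies are $O(\Delta)$. This gives (iii). By \eqref{amp}, at $\xi=0$ and for $0\le t\le y_k$,
\[
r/\ep-2z_p\cos\nu_3t=2\operatorname{Re}\big(e^{i\vartheta_1}\varphi_1e^{i\nu_1t}+i\sqrt2\,e^{-i\vartheta_1}\varphi_2e^{i\nu_2t}\big)+O(\eta^2).
\]
Taking the mean square over $[t_*,t_*+w]$ and using \eqref{phi}, we obtain (v).
\end{proof}

\section{Stability of the cascade}\label{S5}

We return to the original time variable. Fix a large $k_0$ and put $\tau_k=3y_k$, $T=\tau_{k_0}$. For $n\ge k_0$ and $i\in\{0,1\}$ we construct a smooth solution of \eqref{Lg} with
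\[
A=A^n=1+\sum_{k=k_0}^nA_k.
\]

\subsection{The approximate solution}

We choose a signal $G^{(n)}$ of level $n$, called the \emph{seed}, and define $G^{(k-1)}=(G^{(k)})'$ and $Z_k$ by Proposition~\ref{P}. For $i=0$ the seed is zero, and all signals are idle. For $i=1$ we take
\[
G^{(n)}(s)=\fm_n\sigma_n\,\frac2{y_{n+1}}\,\chi_0\Big(\frac{2s}{y_{n+1}}\Big)e^{i\omega_ns}+\cc
\]
By Proposition~\ref{P}(iv), the normalized envelopes $G^+/\int G^+$ at all levels do not depend on $\fm_n$. The strengths obey $\fm_{k-1}=c_k\fm_k^3$, with numbers $c_k$ satisfying $|\log c_k|\le\delta\log\omega_{k-1}$. We therefore set
\begin{equation}\label{shoot}
\fm_{k_0}=1,\qquad\fm_k=(\fm_{k-1}/c_k)^{1/3}\quad(k_0<k\le n).
\end{equation}
By induction $|\log\fm_k|\le\delta\log\omega_k$, so all the signals are active.

For $0\le t\le T$ and $y\ge0$, let $Z$ be the sum of the following pieces, each extended by zero:
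\begin{itemize}
\item the functions $Z_k$, $k_0\le k\le n$;
\item in $y\le y_k/2$, the right-going simple wave with trace $G_k^p(t-y_k/2)$ at $y_k/2$, and for $k=n$ also the one generated by the seed;
\item in $y\le y_k/2$, the left-going simple wave whose trace at $y_k/2$ is the component $L$ of $Z_k$.
\end{itemize}
The $k$-th pump occupies the strip $w_k\le y-t\le2w_k$. The seed occupies $y_{n+1}/2\le y-t\le y_{n+1}$. The $k$-th left-going wave occupies $|t+y-2y_k|\le y_k/10$. By Proposition~\ref{P}(ii) the pieces do not overlap, and they match continuously at the points $y_k/2$. Moreover, $R=0$ at $y=0$.

Let $\mathcal R$ be the residual of $Z$ in \eqref{Lg}. It vanishes for $t\le\tau_{n+1}$. Let $t\in[\tau_{k+1},\tau_k]$ with $k\le n$, and write $\omega=\omega_k$, $z_p=z_p(t-y_k)$. At such times the only pieces present are $Z_k$, the $k$-th left-going wave, the pumps of levels at most $k$, the seed if $k=n$, and the part of $Z_{k+1}$ in $y\ge3y_{k+1}/2$. Hence
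\begin{equation}\label{Zb}
\omega^{1-j}|\partial_t^jZ|\le C_0z_p+1,\qquad1\le j\le3.
\end{equation}
Besides the residuals in Proposition~\ref{P}(i), there is only one error. The $k$-th left-going wave crosses the finer resonators, where $|A-1|\le\omega_{k+1}^{-1/2}$ by \eqref{Ab}. This happens after the time $3y_k/2$. Thus
\begin{equation}\label{res}
\rho(t):=\sum_{j=0}^2\omega^{-j}\|\partial_t^j\mathcal R\|_{L^2(0,\infty)}\le C\omega_k^{-K}+C\omega_{k+1}^{-1/2}\,1_{\{t\ge3y_k/2\}}.
\end{equation}

\subsection{The exact solution}

\begin{Proposition}\label{Ex}
Let $k_0$ be large. The solution $W_{i,n}$ of \eqref{Lg} on $\R$, with $A=A^n$ and with the datum $Z(0,\cdot)$ extended by zero, is smooth on $[0,T]$. For $y\ge0$, the error $e=W_{i,n}-Z$ vanishes if $t\le\tau_{n+1}$, and
\[
|e|+|\partial_te|\le\omega_k^{-2}\qquad\text{if }t\in[\tau_{k+1},\tau_k].
\]
In $y\le0$, the solution is a left-going simple wave with $|\partial_tW_{i,n}|\le1$.
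\end{Proposition}

\begin{proof}
The datum and $A^n$ are smooth. So a smooth solution exists for as long as it stays small and its first derivatives stay bounded. Since $R$ is constant along right-going characteristics in $y\le0$, it vanishes there. In particular $e^R=0$ at $y=0$.

Let $t\in[\tau_{k+1},\tau_k]$, and denote the first component of $Z$ by $\tilde r$. The error satisfies
\begin{equation}\label{err}
b(r)\bA\partial_te+\bJ\partial_ye=-\big(b(r)-b(\tilde r)\big)\bA\partial_tZ-\mathcal R.
\end{equation}
Define
\[
\mathcal E_k(t)^2=\sum_{j=0}^2\omega^{-2j}\int_0^\infty b(r)\,\bA\partial_t^je\cdot\partial_t^je\,dy.
\]
Suppose that $|e|\le\omega^{-1}$ and $|\partial_te|\le1$. Apply $\omega^{-j}\partial_t^j$ to \eqref{err} and multiply by $\omega^{-j}\partial_t^je$. No derivative falls on $A$. The boundary term at $y=0$ is dissipative because $\partial_t^je^R=0$. By \eqref{Zb} and $z_p\le\omega$, every commutator is bounded pointwise by $C(1+z_p)\sum_{j\le2}\omega^{-j}|\partial_t^je|$. Therefore
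\begin{equation}\label{en}
\frac{d}{dt}\mathcal E_k\le C(1+z_p)\mathcal E_k+C\rho,
\end{equation}
where $C$ depends only on $\gamma$. By \eqref{zp} and $\fN\le3\log\omega_{k+1}$, there is an integer $C_*=C_*(\gamma)$ with
\begin{equation}\label{gr}
\exp\int_{\tau_{k+1}}^{\tau_k}C(1+z_p)\,dt\le\omega_{k+1}^{C_*}.
\end{equation}
For $t\ge3y_k/2$ we have $z_p\le1$, so the second term in \eqref{res} is amplified only by a constant. Equation \eqref{err} also controls $\partial_ye$ and $\partial_y\partial_te$ in $L^2$, whence
\begin{equation}\label{sob}
\|e\|_\infty+\|\partial_te\|_\infty\le C\omega^{3/2}(\mathcal E_k+\rho).
\end{equation}

We show by downward induction that $\mathcal E_k\le\omega_k^{-K_*}$ on $[\tau_{k+1},\tau_k]$. We have $\mathcal E_n(\tau_{n+1})=0$. For $k<n$, the induction hypothesis gives $\mathcal E_k(\tau_{k+1})\le\omega_{k+1}^{2-K_*}$. By \eqref{res}, \eqref{en} and \eqref{gr},
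\[
\mathcal E_k\le\omega_{k+1}^{C_*}\big(\omega_{k+1}^{2-K_*}+C\omega_k^{-K}\big)+C\omega_{k+1}^{-1/2}\le C\omega_k^{-K_*-1}.
\]
The last inequality uses the choice of $K_*$, $Q$ and $K$. Since $K_*\ge4$, estimate \eqref{sob} gives $|e|+|\partial_te|\le\omega_k^{-2}$. This improves the assumed bounds and closes the continuity argument.

By Proposition~\ref{P}(iii), the trace of $W_{i,n}$ at $y=0$ and its time derivative are uniformly small. The left-going form of \eqref{sw} then bounds the first derivatives in $y\le0$. In $y\ge0$ they are bounded by the estimates above and \eqref{Lg}. So the solution continues up to the time $T$.
\end{proof}

\section{Limit process}\label{S6}

\subsection{Two families of smooth solutions}

Given $\alpha\in(0,1)$, choose $a<1-\alpha$ and $\alpha'\in(\alpha,1-a)$. By \eqref{Ab}, the $C^{\alpha'}$ norm of $A_k$ is bounded by a negative power of $\omega_k$. The same holds for the $C^1$ norms of the $k$-th pump and of the $k$-th seed. Neither $A_k$ nor the pumps depend on $i$ or $n$. Thus the Lagrangian data $(A^n,W_{i,n}(0))$ converge in $C^{\alpha'}$ to a limit that does not depend on $i$. This limit is smooth for $y\ne0$, and it is as close to $(1,0)$ as we wish if $k_0$ is large.

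For each $k$, the functions $W_{i,n}$ are uniformly Lipschitz on $t\ge\tau_k$ and on $y\le0$. For $t\le\tau_k$ and $y\ge0$, they differ by at most $C\omega_k^{-1/2}$ from the sum of the pumps of levels below $k$, which is uniformly Lipschitz. So both families $\{W_{i,n}\}_n$ are equicontinuous. By Proposition~\ref{P}(v) at the level $k_0$ and Proposition~\ref{Ex},
\begin{equation}\label{sep}
\sup|W_{1,n}-W_{0,n'}|\ge\ep\eta^{5/4}-\ep\eta^{7/4}-2\ep^2>0\qquad\text{for all }n,n'\ge k_0,
\end{equation}
where $\ep$ and $\eta$ belong to the level $k_0$.

The Eulerian position is defined by $\partial_yx=1/\vr$ and $\partial_tx=u$, with $x=\gamma y$ in the undisturbed region on the left. This change of variables is uniformly bi-Lipschitz and continuous under uniform convergence. It is inverted by integrating $\vr$, so different pairs $(A,W)$ give different Eulerian states. Denote the Eulerian solutions by $U_{i,n}$. Their data are bounded in $C^{\alpha'}$ and converge uniformly, hence in $C^\alpha$. Uniform limits of smooth solutions satisfy \eqref{E} and the entropy equation in distributions. Finally, a dilation of $(t,x)$ by a factor larger than one turns $\tau_{k_0}$ into any larger time and does not increase H\"older norms. We have proved the following result.

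\begin{Theorem}\label{T1}
Let $N=1$, $\gamma>1$, $\alpha\in(0,1)$, $\ep_0>0$ and $T>0$. There are a datum $U^0$, smooth outside one point, with $\|U^0-\overline U\|_{C^\alpha(\R)}<\ep_0$, and $C^\infty$ solutions $U_{i,n}$ of \eqref{E} on $[0,T]\times\R$, $i\in\{0,1\}$, $n\ge k_0$, with the following properties.
\begin{enumerate}
\item[(i)] $U_{i,n}(0,\cdot)\to U^0$ in $C^\alpha(\R)$ as $n\to\infty$, for both values of $i$.
\item[(ii)] $|U_{i,n}-\overline U|<\ep_0$ everywhere, and $U_{i,n}=\overline U$ for $|x|\ge5\gamma T$.
\item[(iii)] The closures $\cK_i$ of $\{U_{i,n}\}_n$ in the supremum norm are compact and disjoint.
\item[(iv)] Every subsequential limit as $n\to\infty$ is a continuous weak solution with the datum $U^0$. It conserves entropy, and its velocity and pressure are locally Lipschitz for $t>0$.
\end{enumerate}
\end{Theorem}

From now on we fix a rational $T<1/(10\gamma)$. The solutions of Theorem~\ref{T1} can then be viewed as planar solutions on the unit torus $\Omega$, or on $\R^N$, for any $N$.

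\begin{Theorem}\label{T2}
Let $N\in\{1,2,3\}$ and $\alpha<1$. Suppose that a (DMV) solution $\mathcal V[U_0]$ on $(0,T)\times\Omega$ is assigned to every datum $U_0$ in a $C^\alpha$ neighbourhood of $\overline U$. Then the map $U_0\mapsto\av{\mathcal V[U_0];U}$ is not continuous from $C^\alpha(\Omega)$ to $\mathcal D'((0,T)\times\Omega)$.
\end{Theorem}

\begin{proof}
By Proposition~\ref{WS}, the map sends $U_{i,n}(0)$ to $U_{i,n}$. Both sequences of data converge to $U^0$. Along a subsequence, the solutions converge uniformly to an element of $\cK_0$ and to an element of $\cK_1$, and these are different.
\end{proof}

\begin{Remark}
The same proof applies to any criterion, deterministic or statistical, that returns the smooth solution when there is one. The range of $\alpha$ is sharp. In one dimension, data close to $\overline U$ in the Lipschitz norm have a Lipschitz solution on $[0,T]$, which is unique and stable by the relative entropy inequality.
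\end{Remark}

\subsection{A datum without computable solutions}

\begin{Theorem}\label{T3}
Let $N\in\{1,2,3\}$, let $\gamma>1$ be a computable number, and let $\alpha<1$, $\ep_0>0$. There is a computable datum $U^*$ on $\R^N$, depending only on $x_1$, with $\|U^*-\overline U\|_{C^\alpha}<\ep_0$ and the following properties.
\begin{enumerate}
\item[(i)] System \eqref{E} has a continuous, entropy conserving weak solution on $[0,T]\times\R^N$ with the datum $U^*$.
\item[(ii)] No bounded measure--valued solution on $(0,T)\times\R^N$ with the datum $U^*$ has computable cell averages. In particular, this holds for bounded entropy weak solutions.
\end{enumerate}
\end{Theorem}

\begin{proof}
\emph{The data of Theorem~\ref{T1} are computable.} The construction depends on finitely many rational constants. The profiles $A_k$ and the pumps are given by explicit formulas. The numbers $c_k$ in \eqref{shoot} are integrals of solutions of the linear system \eqref{coop}, whose coefficients and sources are obtained recursively from explicit functions. The initial values of the simple waves \eqref{sw} and the Eulerian coordinate require only integration and the inversion of uniformly monotone functions. Thus the data $U_{i,n}(0)$ are computable, uniformly in $i$ and $n$. They have a common H\"older bound, and
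\begin{equation}\label{eff}
\sup|U_{i,n}(0)-U^0|\le C\omega_n^{-\alpha/2}.
\end{equation}

\emph{The datum.} Enumerate the Turing machines. For $i\in\{0,1\}$, let $\mathcal A_i$ be the set of $j\ge1$ such that the $j$-th machine halts on the input $j$ with the output $i$. No decidable set contains $\mathcal A_1$ and is disjoint from $\mathcal A_0$. Otherwise, the machine that outputs $0$ on this set and $1$ elsewhere gives a contradiction at its own index.

Put $V_j=U_{i,k_0+n}(0)$ if the $j$-th machine halts on $j$ after exactly $n$ steps with the output $i\in\{0,1\}$. Put $V_j=U^0$ in all other cases. By \eqref{eff}, running the machine for a known finite number of steps determines $V_j$ to any given accuracy. So the sequence $(V_j)$ is computable, and so is
\[
U^*(x)=\overline U+\sum_{j\ge1}(V_j-\overline U)(x_1-4^j).
\]
The terms have well separated supports, and their $C^\alpha$ norms are uniformly small when $k_0$ is large. This gives the H\"older bound. Each $V_j$ has a continuous, entropy conserving solution that equals $\overline U$ for $|x_1|\ge1/2$. Placing these solutions side by side proves (i).

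\emph{Separation.} The sets $\cK_0,\cK_1$ are compact and disjoint. Hence the averages over the cells of a sufficiently fine rational partition of $[0,T]\times[-1,1]$ define a linear map $\Pi$ for which $\Pi\cK_0$ and $\Pi\cK_1$ are at a positive distance $d$. Fix a finite rational set within Hausdorff distance $d/4$ of $\Pi\cK_1$. With this finite information, an approximation of $\Pi U$ of fixed accuracy decides whether a given $U\in\cK_0\cup\cK_1$ belongs to $\cK_1$. The test terminates on every input.

Suppose that a bounded measure--valued solution $\mathcal V$ with the datum $U^*$ has computable cell averages. Apply the test to its averages near $x_1=4^j$, taken over the unit cube in the other variables. This defines a decidable set of indices $j$. Let $j\in\mathcal A_i$ be so large that the other terms of $U^*$ lie outside the domain of dependence in \eqref{loc}. Then $V_j$ is smooth, and by \eqref{loc} the solution $\mathcal V$ coincides near $x_1=4^j$ with a translate of $U_{i,k_0+n}\in\cK_i$. So the test returns $i$. After correcting finitely many indices, we obtain a decidable set that separates $\mathcal A_1$ from $\mathcal A_0$. This is a contradiction.
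\end{proof}

Consequently, if any algorithm produces approximations for the datum $U^*$ that converge, even weakly, to a bounded measure--valued solution, then no computable bound on the error of the cell averages tends to zero. This excludes both a priori rates and convergent a posteriori estimators.

\subsection{Finite volume schemes}

Fix a subsequence along which $U_{i,n}\to U_i\in\cK_i$ uniformly, for $i=0,1$.

\begin{Corollary}\label{C}
\begin{enumerate}
\item[(i)] There is $c>0$ such that every continuous map $S:C^\alpha(\Omega)\to L^1((0,T)\times\Omega)$ satisfies $\sup_{i,n}\|S(U_{i,n}(0))-U_{i,n}\|_{L^1}\ge c$. Thus no scheme that is continuous in the data converges uniformly on this $C^\alpha$-precompact set of smooth data.
\item[(ii)] Let a scheme converge in $L^1$ for smooth solutions, and let $\mu\in[0,1]$. There are random data converging to $U^0$ in $C^\alpha$, and mesh sizes $h_n\to0$, such that the laws of the numerical solutions converge to $(1-\mu)\delta_{U_0}+\mu\delta_{U_1}$.
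\item[(iii)] Let $N=1$. For the classical fully discrete Lax--Friedrichs scheme with a fixed small CFL number, there are discrete data converging uniformly to $U^0$ whose numerical solutions stay close to $\overline U$ and generate the non-atomic Young measure $\frac12(\delta_{U_0(t,x)}+\delta_{U_1(t,x)})$.
\end{enumerate}
\end{Corollary}

Here non-atomic means that the measure is not a single Dirac mass on a set of positive measure.

\begin{proof}
For (i), note that $S(U_{i,n}(0))\to S(U^0)$ for both $i$, and take $c=\frac12\|U_0-U_1\|_{L^1}$.

For (ii), choose the datum $U_{1,n}(0)$ with probability $\mu$ and $U_{0,n}(0)$ otherwise. Take $h_n$ so small that both numerical errors are below $1/n$.

For (iii) we use Strang's theorem \cite{S}. A consistent difference scheme with a smooth flux and an $\ell^2$-stable linearization converges uniformly to any $C^\infty$ solution. This applies to the Lax--Friedrichs scheme, so we can choose $h_n$ such that both uniform errors are below $1/n$. In this scheme the nodes $(m\Delta t,jh)$ with $j+m$ even evolve independently of the others. Prescribe the values of $U_{0,n}(0)$ at the even nodes and those of $U_{1,n}(0)$ at the odd nodes. The numerical solution is then within $1/n$ of $U_{0,n}$ on one sublattice, and within $1/n$ of $U_{1,n}$ on the other.
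\end{proof}

\section*{Conclusions}

The convergence theory of \cite{FLM} yields a measure--valued limit along a subsequence, and identifies it when a smooth solution exists. We have shown that for general H\"older data this limit cannot be replaced by a continuously selected solution, and that for some computable data no bounded solution can be computed at all. Both obstructions occur in one dimension and at arbitrarily small amplitude. They also show that the semigroup of small BV solutions, which agrees with smooth solutions, has no extension to a H\"older neighbourhood of a constant state that is continuous and consistent with all smooth solutions.

The results have limits. The data are specially designed and use variations of the entropy in an essential way, so nothing is claimed for generic data or for the barotropic system. Theorem~\ref{T3} concerns bounded solutions in the whole space. It leaves room for methods that converge without any computable error bound. The oscillations in Corollary~\ref{C}(iii) rely on the decoupling of the classical scheme, and we do not show that the semi-discrete schemes of \cite{FLM} generate such oscillations.

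\end{document}
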